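\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Es}{E^s}
\newcommand{\Ec}{E^c}
\newcommand{\Eu}{E^u}
\newcommand{\Ecs}{E^{cs}}
\newcommand{\Ecu}{E^{cu}}
\newcommand{\La}{\Lambda_a}
\newcommand{\Lr}{\Lambda_r}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sans}{\setminus}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\title{Constructing one-dimensional centers from open books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct strongly partially hyperbolic diffeomorphisms with one-dimensional center which escape the topological restrictions known in dimension 3. In every dimension $d\ge5$, there is one on the $d$-torus whose linear part has three eigenvalues equal to one, and there is one on a closed manifold with free fundamental group. The examples are built from open book decompositions of 3-manifolds.
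\end{abstract}

\maketitle

\section{Introduction}

A basic problem in partially hyperbolic dynamics is to decide which manifolds and which homotopy classes contain examples \cite{HP}. Recall that a diffeomorphism of a closed manifold $M$ is \emph{strongly partially hyperbolic} if it preserves a splitting $TM=\Eu\oplus\Ec\oplus\Es$ into non-zero bundles, where $\Eu$ is uniformly expanded, $\Es$ is uniformly contracted, and each bundle dominates the next. Domination is meant pointwise.

In dimension 3, there are strong obstructions. They come from the work of Brin, Burago, and Ivanov \cite{BBI,BI}; see also \cite{Par,HP}.
\begin{itemize}
\item On $\bbT^3$, the linear part of the diffeomorphism is itself partially hyperbolic. In particular, at most one of its eigenvalues has modulus one.
\item The universal cover of the manifold is $\bbR^3$. In particular, the fundamental group is not free.
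\end{itemize}
With a larger center, little of this survives. Gogolev, Ontaneda, and Rodriguez Hertz found examples on simply connected manifolds, with centers of dimension at least four \cite{GOH}.

When $\dim\Ec=1$, the situation in higher dimensions has been much less clear. The known examples come from Anosov diffeomorphisms, circle extensions, and Anosov flows, by taking products and deformations and by constructions such as those of \cite{RHRHU,Ham,BGHP}. To our knowledge, none of them has free fundamental group, and on a torus the linear part always has at most one eigenvalue of modulus one. The available classification results on tori concern deformations of linear maps \cite{FPS} or assume a codimension one condition \cite{Zha,UY}. We show that neither restriction follows from having a one-dimensional center.

\begin{thm}\label{thm:torus}
For every $d\ge5$, there is a strongly partially hyperbolic diffeomorphism of $\bbT^d$ with $\dim\Ec=1$ which is isotopic to $\id_{\bbT^3}\times A$, where $A$ is a hyperbolic automorphism of $\bbT^{d-3}$.
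\end{thm}

The linear part here has a three-dimensional neutral subspace. Thus it has no partially hyperbolic splitting with one-dimensional center, and it has fewer expanding eigenvalues than the dimension of $\Eu$.

\begin{thm}\label{thm:free}
For every $d\ge5$, there is a closed $d$-manifold with non-abelian free fundamental group which supports a strongly partially hyperbolic diffeomorphism with $\dim\Ec=1$.
\end{thm}

Both results come from one construction. Call a matrix $A\in SL(k,\bbZ)$ \emph{admissible} if its eigenvalues are real, positive, distinct, and different from one. Admissible matrices exist for all $k\ge2$: take direct sums of suitable powers of $2\times2$ and $3\times3$ examples.

\begin{thm}\label{thm:book}
Suppose a closed oriented 3-manifold $Y$ has an open book decomposition whose monodromy is pseudo-Anosov, has no interior singularities, and has fractional Dehn twist coefficient zero at every boundary component. If $A\in SL(k,\bbZ)$ is admissible, then $\id_Y\times A$ is isotopic to a strongly partially hyperbolic diffeomorphism of $Y\times\bbT^k$ with $\dim\Ec=1$.
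\end{thm}

The hypothesis on $Y$ is restated in elementary terms in Section~\ref{sec:books}.

\medskip

Our starting point is the shear which Rodriguez Hertz, Rodriguez Hertz, and Ures used to build a center-unstable torus in $\bbT^3$ \cite{RHRHU}. Hammerlindl extended it to skew products
\[
    F(y,v)=(f(y),Av+h(y))
\]
over an arbitrary manifold $Y$, and gave a convenient test for domination \cite{Ham}. (A later extension of his is described in \cite{UY}.) In \cite{Ham}, the shear is applied at sinks and sources of $f$, and the center has the dimension of $Y$. In order to get a one-dimensional center, we use a base map which has only two unstable indices, differing by one, and we shear along its heteroclinic curves. The difficulty is to find such a map whose invariant manifolds are transverse and whose heteroclinic curves have a Lyapunov function.

We put derived-from-Anosov attractors \cite{Sma} on two pages of an open book, and repellers on two others. One-dimensional attractors and repellers on surfaces in 3-manifolds have been studied before \cite{BG,Poc}, and transversality is known to be delicate for them \cite{Poc}. The new ingredient is the model at the binding, given by the two functions in \eqref{eq:model}. For Theorem~\ref{thm:free}, we also use the idea from \cite{GOH} of killing the fundamental group of the fiber by an Euler class.

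All of our examples have a proper attractor, and both of their strong bundles have dimension at least two. We do not settle whether a simply connected manifold can support a system with one-dimensional center. The last paragraph of the paper explains why this construction cannot give one.

\medskip

Section~\ref{sec:shear} gives a general condition under which a shear produces a one-dimensional center. Section~\ref{sec:books} sets up coordinates on an open book, and Section~\ref{sec:base} constructs the base map. Section~\ref{sec:torus} proves Theorems~\ref{thm:book} and~\ref{thm:torus}, and Section~\ref{sec:free} proves Theorem~\ref{thm:free}.

\section{Splittings from shears}\label{sec:shear}

We use three results from \cite{Ham}, numbered as in the arXiv version. By \cite[Proposition 2.2]{Ham}, a uniform exponential estimate for a continuous invariant bundle over a compact invariant set need only be checked on the non-wandering set. By \cite[Corollary 2.3]{Ham}, the same is true of partial hyperbolicity of an invariant splitting. The third result is the following, in which $v^n=DF^nv/\|DF^nv\|$.

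\begin{thm}[{\cite[Theorem 3.5]{Ham}}]\label{thm:extend}
Let $F$ be a diffeomorphism of a closed manifold $M$. Let $Z$ be a compact invariant set which contains the chain recurrent set and has a dominated splitting $E\oplus E'$, with $E$ dominating $E'$. Suppose each point outside $Z$ has a tangent subspace $V$ with $\dim V=\dim E$ such that, for all non-zero $v\in V$, both $v^n$ and $v^{-n}$ have an accumulation point in $T_ZM\sans E'$ as $n\to+\infty$. Then the dominated splitting extends to $M$.
\end{thm}

Let $f$ be a diffeomorphism of a closed manifold $Y$, let $\La$ and $\Lr$ be disjoint compact invariant sets, and put $W=Y\sans(\La\cup\Lr)$. Consider the following condition.
\begin{enumerate}
\item[(M1)] The sets $\La$ and $\Lr$ are hyperbolic, with unstable bundles of dimensions $u$ and $u+1$ respectively. Every point of $W$ has its $\omega$-limit set in $\La$ and its $\alpha$-limit set in $\Lr$.
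\end{enumerate}
Then $\La$ and $\Lr$ form an attractor-repeller pair \cite{Con}. Hence they contain the chain recurrent set, and some compact subset of $W$ meets every orbit in $W$. By stable manifold theory, the vectors whose forward iterates tend to zero form a continuous bundle $\Es_f$ of dimension $\dim Y-u$ over $Y\sans\Lr$. Likewise, there is a continuous bundle $\Eu_f$ of dimension $u+1$ over $Y\sans\La$. We call $f$ \emph{monotone} if it satisfies (M1) and the next two conditions.
\begin{enumerate}
\item[(M2)] Over $W$, the intersection $\Es_f\cap\Eu_f$ is a line. It is spanned by a continuous vector field $c$ with $Df\,c=c\circ f$.
\item[(M3)] There is a smooth function $h:Y\to\bbR$ such that $dh(c)\ge0$ on $W$, and every orbit in $W$ contains a point where $dh(c)>0$.
\end{enumerate}
We say that the \emph{rate of $f$ exceeds} $\lam$ if there is $\nu>\lam$ such that $\|Df^n|_{\Es_f}\|$ and $\|Df^{-n}|_{\Eu_f}\|$ are $O(\nu^{-n})$ on $\La\cup\Lr$. After slightly decreasing $\nu$, these estimates also hold uniformly on compact subsets of $W$.

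If $f$ is monotone, then so is $f^N$, with the function $\sum_{j=0}^{N-1}h\circ f^j$. The rate of $f^N$ exceeds any given number once $N$ is large.

Let $A$ be admissible. Write $\lam_-<1<\lam_+$ for the eigenvalues adjacent to one, and $e_-$ and $e_+$ for corresponding eigenvectors. If $\pi:M\to Y$ is a principal $\bbT^k$-bundle, an \emph{$A$-map} over $f$ is a diffeomorphism $F_0$ of $M$ which covers $f$ and satisfies $F_0(z+v)=F_0(z)+Av$ for $v\in\bbT^k$.

\begin{prop}\label{prop:shear}
Suppose $f$ is monotone with rate exceeding both $\lam_+$ and $1/\lam_-$, and $F_0$ is an $A$-map over $f$. For all large $K$, the diffeomorphism
\[
    F(z)=F_0(z)+K\,h(\pi z)\,(e_++e_-)
\]
is strongly partially hyperbolic with one-dimensional center.
\end{prop}

\begin{proof}
A connection identifies $TM$ with $\pi^*TY\oplus\bbR^k$. Then
\[
    DF(\zeta,\sigma)=\bigl(Df\zeta,\;A\sigma+\beta(\zeta)\bigr),
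    \qquad \beta=\beta_0+K\,dh\,(e_++e_-),
\]
where $\beta_0$ is an $\bbR^k$-valued one-form on $Y$ which does not depend on $K$. Superscripts denote components in an eigenbasis of $A$. Let $k_+$ be the number of eigenvalues greater than one. Choose
\[
    1/\nu<t_-<\lam_-\quad\text{and}\quad\lam_+<t_+<\nu
\]
such that $\lam_\pm$ are the only eigenvalues in $[t_-,t_+]$.

\emph{The splitting over $\La\cup\Lr$.}
Let $Z=\pi^{-1}(\La\cup\Lr)$. This set contains the chain recurrent set of $F$. For $t\in\{t_-,1,t_+\}$, the cocycle $t^{-1}DF$ over $Z$ is an extension of the hyperbolic cocycle $t^{-1}Df$ by the hyperbolic matrix $t^{-1}A$, and so it is hyperbolic. Write $U_t\oplus S_t$ for its unstable and stable bundles. Define
\[
    (\Eu,\Ec,\Es)=
    \begin{cases}
    (U_1,\ \bbR e_-,\ S_{t_-})&\text{over }\La,\\
    (U_{t_+},\ \bbR e_+,\ S_1)&\text{over }\Lr.
    \end{cases}
\]
This is a strongly partially hyperbolic splitting over $Z$, and $\dim\Eu=u+k_+$ in both cases. Note that $\Ecs=S_1$ over $\La$ and $\Ecs=S_{t_+}$ over $\Lr$.

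\emph{The choice of $K$.}
For $y\in W$, define
\[
    \Phi_\pm(y)=\sum_{n\in\bbZ}\lam_\pm^{-n-1}\,\beta^\pm\bigl(c(f^ny)\bigr).
\]
Since $\|c(f^ny)\|=O(\nu^{-|n|})$, these series converge uniformly on compact subsets of $W$. Each $\Phi_\pm$ has the form $\Phi^0_\pm+K\Phi^1_\pm$ with $\Phi^0_\pm$ and $\Phi^1_\pm$ continuous, and $\Phi^1_\pm>0$ by (M3). Also $\Phi_\pm\circ f=\lam_\pm\Phi_\pm$. As a compact set meets every orbit in $W$, both $\Phi_+$ and $\Phi_-$ are positive on $W$ when $K$ is large. Fix such a $K$.

\emph{Extending the splitting.}
For a point $z$ over $y\in W$, let $V$ be the space of those $v\in T_zM$ for which $t_+^n\|DF^{-n}v\|$ is bounded as $n\to+\infty$. Write $DF^nv=(\zeta_n,\sigma_n)$, so that
\[
    \sigma^j_{n+1}=\lam_j\sigma^j_n+\beta^j(\zeta_n)
\]
for each eigenvalue $\lam_j$ of $A$. If $v\in V$, then $\zeta_0\in\Eu_f(y)$. Given such a $\zeta_0$, the recurrence places no condition on $\sigma^j_0$ when $\lam_j>t_+$, and it forces
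\[
    \sigma_0^j=\sum_{n\le-1}\lam_j^{-n-1}\beta^j(\zeta_n)
\]
when $\lam_j<t_+$. Therefore $\dim V=(u+1)+(k_+-1)=\dim\Eu$.

We claim that no non-zero $v\in V$ has $DF^nv\to0$ as $n\to+\infty$. For such a vector, $\zeta_0\in\Es_f(y)$ and
\[
    \sigma_0^+=-\sum_{n\ge0}\lam_+^{-n-1}\beta^+(\zeta_n).
\]
By (M2), $\zeta_0=\tau c(y)$ for some $\tau\in\bbR$. Comparing the two formulas for $\sigma_0^+$ gives $\tau\Phi_+(y)=0$, so $\zeta_0=0$. Then $\sigma_0$ lies in a sum of expanding eigenspaces, and so $\sigma_0=0$. This proves the claim.

Take a non-zero $v\in V$. If every accumulation point of $v^n$ were in $\Ecs=S_1$, then $DF^nv$ would tend to zero, contrary to the claim. If every accumulation point of $v^{-n}$ were in $\Ecs=S_{t_+}$, then $t_+^n\|DF^{-n}v\|$ would grow exponentially, contrary to the definition of $V$. Hence Theorem~\ref{thm:extend} extends $\Eu\oplus\Ecs$ to a dominated splitting on $M$.

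Now apply the same argument to $F^{-1}$, using the vectors for which $t_-^{-n}\|DF^nv\|$ is bounded. This time the claim follows from $\Phi_-\ne0$, and the conclusion is that $\Ecu\oplus\Es$ extends to $M$. Dominated splittings are nested, so $\Ec=\Ecu\cap\Ecs$ is a line bundle and $TM=\Eu\oplus\Ec\oplus\Es$. This splitting is strongly partially hyperbolic on the non-wandering set, and therefore on $M$.
\end{proof}

\section{Coordinates on an open book}\label{sec:books}

Let $S$ be a closed oriented surface and $\Sigma\subset S$ a non-empty finite set. Let $\psi$ be an orientation preserving pseudo-Anosov map of $(S,\Sigma)$ with dilatation $\mu=e^a$. We assume that all singularities lie in $\Sigma$, where one-pronged singularities are allowed, and that $\psi$ fixes each point of $\Sigma$ and each prong there.

The surface $S\sans\Sigma$ has flat coordinates $(x,w)$, defined up to translation and a common sign, in which $\psi$ is $(x,w)\mapsto(\mu x,w/\mu)$. Near a point of $\Sigma$, the map $\psi$ is the time-one map of the flow $\dot x=ax$, $\dot w=-aw$.

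For $m\in\{0,1\}$, consider the mapping torus
\[
    Y_0=\bigl((S\sans\Sigma)\times\bbR\bigr)\big/\,(z,\theta+2\pi)\sim(\psi^mz,\theta).
\]
In each end of $Y_0$, a prong traces out an isotopy class of closed curves which meet each fiber once. Let $Y(\psi,m)$ be the closed manifold obtained by Dehn filling along these curves. The fibers $\theta=\text{const}$ are the \emph{pages} of an open book, and the cores of the filling tori form its \emph{binding}. The manifolds in Theorem~\ref{thm:book} are exactly those of the form $Y(\psi,1)$. The manifold $Y(\psi,0)$ is an open book with trivial monodromy.

Write $Y=Y(\psi,m)$. Choose a smooth non-decreasing function $p$ with $p(\theta+2\pi)=p(\theta)+ma$ whose derivative is supported where $|\cos2\theta|\le\frac12$. Near a point of $\Sigma$ with $j$ prongs, define $\rho>0$ and $\varphi\in\bbR/j\pi\bbZ$ by
\[
    e^{p(\theta)}x=\rho\cos\varphi,\qquad e^{-p(\theta)}w=\rho\sin\varphi.
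\]
Then $(\rho,\varphi,\theta)$ are coordinates on an end of $Y_0$. Put
\[
    r=\log\rho,\qquad \xi=\rho\cos\theta,\qquad\eta=\rho\sin\theta.
\]
The coordinates $(\xi,\eta,\varphi)$ extend over the filling torus, and the binding is $\xi=\eta=0$.

We call the sets $\rho\le R$ the \emph{tubes}, and the union of the sets $\rho\le1$ the \emph{core}. By rescaling the flat structure, we may take $R$ as large as we like while keeping the tubes embedded and disjoint. When $j$ is odd, $\cos\varphi$ and $\sin\varphi$ are defined only up to sign. This does no harm, as the one-forms below are used only up to sign.

Set $\kappa=3a/2$, and fix $0<\ep<\frac14$ with
\begin{equation}\label{eq:eps}
    \tanh(\kappa/2)<1-6\ep^2.
\end{equation}
Choose a smooth function $\chi(r)$ with $\chi=1$ for $r\le0$ and $\chi=0$ for $r\ge r_1$, such that $\chi'<0$ on $(0,r_1)$ and $ma|\chi'|\le\frac12$. When $m=0$, we use one fixed $\chi$ for all $\psi$.

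Let $\theta_a$ be the point of $\pi\bbZ$ nearest to $\theta$, and let $\theta_r$ be the point of $\frac\pi2+\pi\bbZ$ nearest to $\theta$. In the tubes, define
\begin{align*}
    G_1&=r+\chi\log|\cos\theta|+(1-\chi)\bigl(p(\theta_a)-p(\theta)\bigr)
        &&\text{where }\cos\theta\ne0,\\
    G_2&=r+\chi\log|\sin\theta|+(1-\chi)\bigl(p(\theta)-p(\theta_r)\bigr)
        &&\text{where }\sin\theta\ne0.
\end{align*}
The conditions on $\chi$ give $\del_rG_1\ge\frac12$ and $\del_rG_2\ge\frac12$. Put
\[
    \hat x=e^{G_1}\cos\varphi,\qquad\hat w=e^{G_2}\sin\varphi.
\]
For $r\ge r_1$, these functions are $e^{p(\theta_a)}x$ and $e^{-p(\theta_r)}w$. In the core, they are, up to sign,
\begin{equation}\label{eq:model}
    \xi\cos\varphi\quad\text{and}\quad\eta\sin\varphi.
\end{equation}
Therefore $d\hat x$ and $d\hat w$ extend to continuous one-forms $\omega_1$ and $\omega_2$, defined up to sign, on the compact sets
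\[
    U_1=\{|\cos\theta|\ge\ep\}\cup\text{core}
    \quad\text{and}\quad
    U_2=\{|\sin\theta|\ge\ep\}\cup\text{core}
\]
respectively. The form $\omega_1$ vanishes only at points of the core where $\xi=\cos\varphi=0$. The form $\omega_2$ vanishes only at points of the core where $\eta=\sin\varphi=0$.

\section{The dynamics in the base}\label{sec:base}

Let $\vartheta$ be the time-one map of the flow $\dot\theta=-\kappa\sin\theta\cos\theta$. We call the two pages with $\sin\theta=0$ \emph{attracting} and the two with $\cos\theta=0$ \emph{repelling}. These four are the \emph{special} pages.

\begin{prop}\label{prop:base}
There is a monotone diffeomorphism $f$ of $Y(\psi,m)$ which equals $(z,\theta)\mapsto(\psi z,\vartheta\theta)$ outside the tubes. It preserves the page $\theta=0$ and is homotopic to $\psi$ on that page. If $m=0$, the rate of $f$ exceeds $\mu^{c_0}$, where $c_0>0$ is an absolute constant.
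\end{prop}

Before giving the details, we describe the picture. Between special pages, the heteroclinic curves run across the pages, from a repelling page to an attracting one. On each special page, the dynamics is a derived-from-Anosov map with a hole around the binding. The four holes meet along the binding, which is an invariant circle with alternating saddles of unstable index one and two. The stable and unstable foliations are given by $\omega_1$ and $\omega_2$. These forms are dependent only along one-dimensional separatrices of the saddles, and those separatrices belong to the attractor or to the repeller.

\subsection*{The definition of $f$}
In the tubes, we look for a vector field $X$ of the form
\[
    \dot\theta=-\kappa\sin\theta\cos\theta,\qquad
    \dot\varphi=-\delta\sin\varphi\cos\varphi,
\]
with $\dot r$ and $\delta$ to be determined. The identities $X\hat x=a\hat x$ and $X\hat w=-a\hat w$ follow respectively from
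\begin{align}
    \dot r\,\del_rG_1+\dot\theta\,\del_\theta G_1+\delta\sin^2\varphi&=a,\label{eq:one}\\
    \dot r\,\del_rG_2+\dot\theta\,\del_\theta G_2-\delta\cos^2\varphi&=-a.\label{eq:two}
\end{align}
Off the special pages, this is a linear system for $(\dot r,\delta)$. Up to sign, its determinant is
\begin{equation}\label{eq:det}
    \del_rG_1\cos^2\varphi+\del_rG_2\sin^2\varphi\ge\tfrac12.
\end{equation}
Let $\delta_1$ be the value of $\delta$ in its solution, and put $\delta_0=2a-\kappa\chi(r)$. Let $b(\theta)$ be a smooth function which equals one where $\min(|\sin\theta|,|\cos\theta|)\ge\ep$ and vanishes near the special pages. Define
\[
    \delta=b\,\delta_1+(1-b)\,\delta_0.
\]
Then define $\dot r$ by \eqref{eq:one} where $|\cos\theta|\ge\ep$, and by \eqref{eq:two} where $|\sin\theta|\ge\ep$. The two definitions agree on the overlap.

In the core, subtracting the equations gives $\delta_1=\delta_0=a/2$. So both equations hold there, and
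\begin{equation}\label{eq:core}
    X=a(\xi\del_\xi-\eta\del_\eta)-\tfrac a2\,c,
\end{equation}
where
\begin{equation}\label{eq:c}
    c=\xi\sin^2\varphi\,\del_\xi-\eta\cos^2\varphi\,\del_\eta+\sin\varphi\cos\varphi\,\del_\varphi.
\end{equation}
In particular, $X$ extends smoothly over the binding.

For $r\ge r_1$, we have $\delta_1=\delta_0=2a$ wherever $p'=0$, and $b=1$ wherever $p'\ne0$. So both equations hold there too, and $X$ is given by $\dot x=ax$, $\dot w=-aw$ together with the equation for $\theta$.

For $R$ large, the time-one map of $X$ therefore glues with $(z,\theta)\mapsto(\psi z,\vartheta\theta)$ to give a diffeomorphism $f$ of $Y$. Its restriction to the page $\theta=0$ is homotopic to $\psi$. Reversing time and exchanging $(\xi,x,\cos)$ with $(\eta,w,\sin)$ exchanges \eqref{eq:one} with \eqref{eq:two}. We use this symmetry to omit half of each argument below.

\begin{lemma}\label{lemma:forms}
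We have $f(U_1)\subset U_1$ and $f^{-1}(U_2)\subset U_2$. On $U_1$, the pullback of $\omega_1$ by $f$ is $\pm\mu\,\omega_1$. On $U_2$, the pullback of $\omega_2$ by $f^{-1}$ is $\pm\mu\,\omega_2$.
\end{lemma}

\begin{proof}
The function $|\cos\theta|$ does not decrease along orbits. In the core,
\begin{equation}\label{eq:rdot}
    \dot r=a-\kappa\sin^2\theta-\tfrac a2\sin^2\varphi,
\end{equation}
which is negative when $|\cos\theta|\le\ep$. So a trajectory can leave the core only where $|\cos\theta|>\ep$, and $U_1$ is forward invariant. The formula for $\omega_1$ holds because $X\hat x=a\hat x$ on the part of $U_1$ in the tubes, and because $\psi$ multiplies $dx$ by $\pm\mu$.
\end{proof}

\subsection*{The attractor and the repeller}
On an attracting page, use the rescaled flat coordinates $(x,w)=\rho(\cos\varphi,\sin\varphi)$. There $G_1=r$ and $\delta=\delta_0$, and so $X$ is
\begin{equation}\label{eq:DA}
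    \dot x=ax,\qquad\dot w=-a\bigl(1-\tfrac32\chi(r)\bigr)w.
\end{equation}
Define $r_*$ by $\chi(r_*)=\frac23$. On these pages, $\dot r>0$ for $r<r_*$ and $\dot r\ge0$ for $r=r_*$. Removing the sets $r<r_*$ from the attracting pages thus leaves a compact forward invariant set $N$. Let $\cA$ be the maximal invariant subset of $N$. Define $\cR$ symmetrically in the repelling pages.

The fixed points on the binding form two finite sets, $P=\{\sin\varphi=0\}$ and $Q=\{\cos\varphi=0\}$. By \eqref{eq:core}, the eigenvalues of $X$ in the directions $(\xi,\eta,\varphi)$ are $(a,-\frac a2,-\frac a2)$ at $P$ and $(\frac a2,-a,\frac a2)$ at $Q$. In the core,
\[
    W^u(P)=\{\eta=\sin\varphi=0\}\quad\text{and}\quad W^s(Q)=\{\xi=\cos\varphi=0\}.
\]
Define
\[
    \La=\cA\cup W^u(P),\qquad\Lr=\cR\cup W^s(Q),\qquad W=Y\sans(\La\cup\Lr).
\]

\begin{lemma}\label{lemma:limits}
The sets $\La$ and $\Lr$ are compact and disjoint. Each point of $W$ has its $\omega$-limit set in $\La$ and its $\alpha$-limit set in $\Lr$. If an orbit in $W$ lies in a special page or in the binding, then it converges to a point of the binding in at least one time direction.
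\end{lemma}

\begin{proof}
Consider a point which is neither on a repelling page nor on the binding. Along its forward orbit, $\theta$ tends to $\pi\bbZ$. Fix $r'<r_*$. By \eqref{eq:rdot}, \eqref{eq:DA}, and continuity, $\dot r$ has a positive lower bound on $\{r\le r'\}$ when $\theta$ is near $\pi\bbZ$. So the orbit eventually leaves $\{r\le r'\}$ and does not return. Its $\omega$-limit set lies in $N$, and hence in $\cA$. In particular, $\La$ is compact.

Next consider a point of an attracting page which is not in $\cA$. Its backward orbit enters $\{r<r_*\}$ and then tends to the binding. As $\dot\varphi=-\delta_0\sin\varphi\cos\varphi$ with $\delta_0\ge a/2$, it converges to a point of $Q$ unless it lies in $W^u(P)$.

On the binding, every non-fixed orbit goes from $Q$ to $P$. These three facts and their symmetric versions give the statements about limits. Finally, $\La\sans P$ lies in the attracting pages and $\Lr\sans Q$ lies in the repelling pages, so the two sets are disjoint.
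\end{proof}

\begin{lemma}\label{lemma:hyp}
Condition {\rm(M1)} holds with $u=1$. The rate of $f$ exceeds $\mu^{c_0}$ for some $c_0>0$ which depends only on $\chi$.
\end{lemma}

\begin{proof}
The form $\omega_1$ does not vanish on $\La$. By Lemma~\ref{lemma:forms}, its kernel is an invariant plane field over $\La$, and $Df$ expands the quotient by $\mu$. It is enough to show that the kernel is contracted at a suitable rate, and we need only do so on $\cA\cup P$. At $P$, the contraction is $\mu^{-1/2}$.

Over $\cA$, the kernel contains the invariant line spanned by $\del_w$ in the page. The quotient of the kernel by this line is the $\theta$ direction, which is contracted by $e^{-\kappa}$. Outside the tubes, $\del_w$ is contracted by $\mu^{-1}$. Inside them, \eqref{eq:DA} gives
\[
    \frac{\del\dot w}{\del w}=-a\ell,\qquad
    \ell=1-\tfrac32\chi(r)-\tfrac32\chi'(r)\sin^2\varphi.
\]
On $\{r\ge r_*\}$, the function $\ell$ is non-negative, and it vanishes only where $r=r_*$ and $\sin\varphi=0$. It equals one for $r\ge r_1$.

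Let $C$ be the set of points whose backward trajectory under \eqref{eq:DA} stays in $\{r\ge r_*\}$. This set is closed and invariant under the flow, and it contains the part of $\cA$ in the tubes. It is disjoint from $\{\sin\varphi=0\}$, since there the backward trajectory tends to the origin. Hence $\ell\ge c_1$ on $C$ for some $0<c_1\le\frac12$. The trajectories of \eqref{eq:DA} depend only on $\chi$, and so the same is true of $c_1$. Thus $\del_w$ is contracted by at least the factor $\mu^{-c_1}$ on $\cA$.

It follows that $\La$ is hyperbolic with one-dimensional unstable bundle. By symmetry, $\Lr$ is hyperbolic with one-dimensional stable bundle. We may take $c_0=c_1/2$.
\end{proof}

\subsection*{The heteroclinic curves}
Let $O=U_1\cap U_2$. Off the core, $O$ is given by $|\cos2\theta|\le1-2\ep^2$. Each iterate of $f$ decreases $\log|\tan\theta|$ by $\kappa$, and $\cos2\theta=-\tanh\log|\tan\theta|$. By \eqref{eq:eps}, every orbit off the special pages and the binding contains a point where
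\begin{equation}\label{eq:window}
    |\cos2\theta|<1-6\ep^2.
\end{equation}
With Lemma~\ref{lemma:limits}, this shows that every orbit in $W$ meets the interior of $O$.

\begin{lemma}\label{lemma:transverse}
Condition {\rm(M2)} holds. In the core, $c$ is given by \eqref{eq:c}. On $O$, away from the binding, $d\theta(c)=-\sin\theta\cos\theta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:forms}, a vector based in $U_1$ whose forward iterates tend to zero lies in $\ker\omega_1$. Comparing dimensions gives $\Es_f=\ker\omega_1$ on $U_1\sans\Lr$. Likewise, $\Eu_f=\ker\omega_2$ on $U_2\sans\La$.

In the core,
\[
    d(\xi\cos\varphi)\wedge d(\eta\sin\varphi)
    =\sin\varphi\cos\varphi\,d\xi\wedge d\eta
    +\eta\cos^2\varphi\,d\xi\wedge d\varphi
    +\xi\sin^2\varphi\,d\eta\wedge d\varphi.
\]
This form vanishes only on $W^u(P)\cup W^s(Q)$, which is disjoint from $W$. Elsewhere, its kernel is spanned by the vector field \eqref{eq:c}, which satisfies $d\theta(c)=-\sin\theta\cos\theta$.

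On the rest of $O$, the forms $\omega_1$, $\omega_2$, and $d\theta$ are independent. In the tubes this follows from \eqref{eq:det}, and outside the tubes it is clear. Define $c$ there by $\omega_1(c)=\omega_2(c)=0$ and $d\theta(c)=-\sin\theta\cos\theta$. This gives a continuous vector field on $O\cap W$ which spans $\Es_f\cap\Eu_f$.

By Lemma~\ref{lemma:forms}, each orbit meets $O$ in a set of consecutive iterates. Suppose $y$ and $f(y)$ lie in $O\cap W$. If $y$ is off the special pages and the binding, then $Df\,c(y)=c(f(y))$, because $\vartheta$ preserves the vector field $\sin\theta\cos\theta\,\del_\theta$. Otherwise, the trajectory of $X$ from $y$ to $f(y)$ lies in the core, and the same identity holds because $c$ commutes with \eqref{eq:core}. As every orbit in $W$ meets the interior of $O$, the field $c$ extends by invariance to a continuous vector field on $W$.
\end{proof}

\begin{lemma}\label{lemma:lyap}
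Condition {\rm(M3)} holds.
\end{lemma}

\begin{proof}
Choose a smooth function $g(\rho)$ which is a positive multiple of $\rho^2$ near zero, equals one for $\rho\ge\frac12$, and satisfies $0\le\rho g'\le2g$. Choose a smooth function $s(\rho)\in[0,1]$ which equals one for $\rho\le\frac12$ and vanishes for $\rho\ge\frac34$. For a small constant $0<\gamma<\ep^2$, put
\[
    L=g(\rho)\cos2\theta-\gamma\,s(\rho)\cos2\varphi.
\]
Extended by $\cos2\theta$ outside the tubes, $L$ is a smooth function on $Y$.

For $\rho\le\frac12$, a direct calculation with \eqref{eq:c} gives
\begin{equation}\label{eq:dL}
\begin{split}
    dL(c)={}&\rho g'\,\bigl(\cos^2\theta\sin^2\varphi+\sin^2\theta\cos^2\varphi\bigr)\\
    &+\bigl(g-\tfrac12\rho g'\bigr)\sin^22\theta+\gamma\sin^22\varphi.
\end{split}
\end{equation}
This is non-negative, and it is positive off the special pages and the binding. Near the binding, it equals a positive multiple of $\xi^2\sin^2\varphi+\eta^2\cos^2\varphi$ plus $\gamma\sin^22\varphi$. So it is also positive at all points of $W$ near the binding.

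Let $J=(-1+4\ep^2,\,1-4\ep^2)$. Consider a point outside $\{\rho\le\frac12\}$ at which $L\in J$. Then $|\cos2\theta|<1-3\ep^2$, and the point lies in $O$. By Lemma~\ref{lemma:transverse}, $dL(c)=\sin^22\theta+O(\gamma)$ there, and the error term is supported in the core. Take $\gamma$ small enough that $dL(c)>0$ at all such points.

Let $H:\bbR\to\bbR$ be smooth, with $H'>0$ on $J$ and $H'=0$ elsewhere, and put $h=H\circ L$. We have shown that $dh(c)\ge0$ on $W$. An orbit off the special pages and the binding has a point satisfying \eqref{eq:window}. At that point, $L\in J$ and $dL(c)>0$. Any other orbit in $W$ has points arbitrarily close to the binding, and again $L\in J$ and $dL(c)>0$ at these points.
\end{proof}

Lemmas~\ref{lemma:hyp}, \ref{lemma:transverse}, and~\ref{lemma:lyap} together prove Proposition~\ref{prop:base}.

\section{Proofs of Theorems \ref{thm:book} and \ref{thm:torus}}\label{sec:torus}

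\begin{proof}[Proof of Theorem~\ref{thm:book}]
Let $f$ be the diffeomorphism of $Y=Y(\psi,1)$ given by Proposition~\ref{prop:base}. We first show that $f$ is isotopic to the identity. On $Y_0$, the map $(z,\theta)\mapsto(\psi z,\theta)$ is the time-$2\pi$ map of the suspension flow, and $(z,\theta)\mapsto(z,\vartheta\theta)$ is also the time-one map of a flow. Cut off both vector fields inside the core to get flows on $Y$. For $R$ large, composing with these flows isotopes $f$ to a diffeomorphism supported in the interiors of the tubes. A diffeomorphism of a solid torus which is the identity near the boundary is isotopic to the identity relative to the boundary. Hence $f$ is isotopic to the identity.

Choose $N$ such that the rate of $f^N$ exceeds $\lam_+$ and $1/\lam_-$, and apply Proposition~\ref{prop:shear} to $F_0=f^N\times A$. The resulting diffeomorphism is isotopic to $F_0$ by letting $K$ decrease to zero, and so it is isotopic to $\id_Y\times A$.
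\end{proof}

Theorem~\ref{thm:torus} follows from Theorem~\ref{thm:book} and the next lemma.

\begin{lemma}
The 3-torus is of the form $Y(\psi,1)$.
\end{lemma}

\begin{proof}
Let $S=\bbT^2/\{\pm1\}$, and let $\Sigma$ consist of its four cone points. The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ induces a pseudo-Anosov map of $(S,\Sigma)$ with a one-pronged singularity at each cone point and no other singularities. It represents the 3-braid $B=\sigma_1\sigma_2^{-1}$, with the fixed cone point playing the role of the boundary of the disk. Let $\psi$ be its cube. Then $\psi$ fixes each point of $\Sigma$, and so it fixes each prong.

The closure of $B^3$ is the Borromean rings, and $Y_0$ is the complement in $S^3$ of the rings and the braid axis. Each filling curve meets each fiber once. On the three rings, these curves are therefore given by integer framings $n_1,n_2,n_3$. On the axis, the filling curve is a meridian plus $n_0$ longitudes.

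By uniqueness of pseudo-Anosov representatives, the filling curves are preserved up to isotopy by any homeomorphism of $Y_0$ which preserves the fibration and its co-orientation. The rotation of order three about the axis permutes the rings cyclically, so $n_1=n_2=n_3$.

The braid $B$ is conjugate to its mirror image $\sigma_1^{-1}\sigma_2$. Indeed, conjugating by the half twist gives $\sigma_2\sigma_1^{-1}$, and this is conjugate to $\sigma_1^{-1}\sigma_2$. Hence there is an orientation reversing homeomorphism of $S^3$ which preserves the union of the rings, the axis, and each fiber. It changes the sign of the framings. On the axis, it preserves the meridian and reverses the longitude. Thus all of the $n_i$ are zero.

So $Y(\psi,1)$ is the result of zero-framed surgery on the Borromean rings, which is $\bbT^3$ \cite{GS}.
\end{proof}

\section{Free fundamental groups}\label{sec:free}

For Theorem~\ref{thm:free}, we use a non-trivial torus bundle over $Y(\psi,0)$. The fiber map $A$ must now appear in the action of $f$ on homology, so passing to an iterate no longer helps to make the base dominate. Instead, we choose $\psi$ with large dilatation and fixed action on homology.

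\begin{lemma}\label{lemma:dilate}
Let $S$ be a closed oriented surface of genus $k\ge2$. Every element of $Sp(2k,\bbZ)$ is induced by pseudo-Anosov maps of $S$ with arbitrarily large dilatation.
\end{lemma}

\begin{proof}
The matrix is induced by some mapping class $\phi$, and there is a pseudo-Anosov class $\tau$ which acts trivially on homology \cite{FM}. We use three facts from \cite{MM}. The curve graph is Gromov hyperbolic. The classes which act on it with positive translation length are exactly the pseudo-Anosov classes. The systole map from Teichm\"uller space to the curve graph is coarsely Lipschitz.

Let $\tau^\pm$ be the fixed points of $\tau$ at infinity. After composing $\phi$ with a conjugate of $\tau$ if necessary, we have $\phi(\tau^+)\ne\tau^-$. By hyperbolicity, the translation length of $\tau^n\phi$ then tends to infinity with $n$. So $\tau^n\phi$ is pseudo-Anosov for large $n$. Its translation length in Teichm\"uller space, which is the logarithm of its dilatation, tends to infinity as well.
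\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Let $k=d-3$, and fix an admissible matrix $A_0\in SL(k,\bbZ)$. Let $c_0$ be the constant of Proposition~\ref{prop:base}. By Lemma~\ref{lemma:dilate}, there is a pseudo-Anosov map $\psi$ of the surface of genus $k$ which acts on homology as $A_0\oplus(A_0^{T})^{-1}$, and whose dilatation $\mu$ is so large that $\mu^{c_0}$ exceeds the spectral radii of $A_0$ and $A_0^{-1}$. These properties persist when $\psi$ and $A_0$ are replaced by a common power. We may therefore assume that $\psi$ fixes each of its singularities and prongs. Let $\Sigma$ be its singular set, which is non-empty as $k\ge2$.

Let $Y=Y(\psi,0)$, and let $f$ be given by Proposition~\ref{prop:base}. As an open book with trivial monodromy, $Y$ is a connected sum of $2k+|\Sigma|-1$ copies of $S^1\times S^2$, and the inclusion of a page induces an isomorphism of fundamental groups. By duality,
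\[
    H_2(Y;\bbQ)\cong H^1(Y;\bbQ)\cong H^1(S\sans\Sigma;\bbQ)\cong H_1(S,\Sigma;\bbQ),
\]
and under these isomorphisms $f_*$ corresponds to $\psi_*$.

The map $\psi_*$ acts trivially on the quotient of $H_1(S,\Sigma;\bbQ)$ by $H_1(S;\bbQ)$, and it does not have one as an eigenvalue on $H_1(S;\bbQ)$. So $H_1(S;\bbQ)$ has an invariant complement. Hence there is a surjection $e:H_2(Y;\bbQ)\to\bbQ^k$ with $e\circ f_*=A_0\circ e$. The image of $H_2(Y;\bbZ)$ is an $A_0$-invariant lattice. Identifying this lattice with $\bbZ^k$, we obtain a surjection
\[
    e:H_2(Y;\bbZ)\to\bbZ^k\quad\text{with}\quad e\circ f_*=A\circ e,
\]
where $A\in SL(k,\bbZ)$ has the same eigenvalues as $A_0$.

Since $H_1(Y;\bbZ)$ is free, $e$ defines a class in $H^2(Y;\bbZ^k)$. Let $M\to Y$ be the smooth principal $\bbT^k$-bundle with this Euler class. The pullback $f^*M$ has the same Euler class as the bundle obtained from $M$ by applying $A$ to its transition functions. These two bundles are therefore isomorphic, and an isomorphism gives an $A$-map of $M$ over $f$; compare \cite[Section 5]{GOH}. The rate of $f$ exceeds $\mu^{c_0}$, so Proposition~\ref{prop:shear} gives a strongly partially hyperbolic diffeomorphism of $M$ with one-dimensional center.

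Finally, consider the exact sequence
\[
    \pi_2(Y)\to\bbZ^k\to\pi_1(M)\to\pi_1(Y)\to1.
\]
Up to sign, the first map is the Hurewicz map followed by $e$. Every class in $H_2(Y;\bbZ)$ is spherical, so this map is onto. Therefore $\pi_1(M)\cong\pi_1(Y)$, which is free of rank at least four.
\end{proof}

In this last construction, the fundamental group of the fiber is killed completely, but that of the base survives. This cannot be avoided with a three-dimensional base. If $M$ were simply connected, then $Y$ would be a homotopy 3-sphere. Every principal torus bundle over it would be trivial, and the fiber would contribute $\bbZ^k$ to $\pi_1(M)$. Proposition~\ref{prop:shear}, however, holds in all dimensions. A simply connected example would follow from a monotone diffeomorphism of a simply connected manifold, provided that its action on $H_2$ has an admissible quotient whose eigenvalues $\lam_+$ and $1/\lam_-$ are exceeded by its rate. We do not know whether such a diffeomorphism exists.

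\end{document}
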